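# Motion planning for unit disks is hard in a convex polygon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether $k$ unit disks can be moved between two given configurations inside a *convex* polygon is PSPACE-complete. Hardness for unit disks was previously known only in polygons with holes. Parameterized by $k$, the problem is XL-hard, and hence W[$t$]-hard for every $t$. Under the Exponential Time Hypothesis it has no $f(k)N^{o(k)}$ algorithm, so the classical $N^{O(k)}$ algorithms are optimal up to a constant factor in the exponent. We prove the same parameterized lower bounds for unit squares among polygonal obstacles.

## 1. Introduction

An instance of *motion planning* consists of a polygonal workspace, $k$ translating robots, and start and target configurations. Coordinates are rational, and $N$ is the bit length of the instance. A configuration is *feasible* if the robots lie in the workspace and have disjoint interiors. The question is whether there is a *motion*: a continuous path of feasible configurations from the start to the target.

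### Previous results

**Algorithms.** Schwartz and Sharir [14] studied the problem for disks. Ramanathan and Alagar [13] gave an $O(n^k)$ algorithm for $k$ disks among $n$ walls and conjectured that it is optimal (see [12]). General real-algebraic methods solve the problem, for disks or squares, in time $N^{O(k)}$ [4] and in polynomial space [8].

**Hardness for unbounded $k$.** Hopcroft, Schwartz and Sharir [11] proved PSPACE-hardness for rectangles of different sizes in a box. Their aim was to find hard systems with geometry as simple as possible. For disks, the results have been as follows.

| Disks | Workspace | Hardness | Source |
|---|---|---|---|
| several sizes | simple polygon | NP | Spirakis and Yap [16] |
| two sizes | polygon with holes | PSPACE | Brocken et al. [7] |
| one size | polygon with holes | PSPACE | Abrahamsen et al. [1] |
| **one size** | **convex polygon** | **PSPACE** | **this paper** |

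For unit squares, PSPACE-hardness is known with holes [15] and in simple polygons [1].

**Dependence on $k$.** Kanj and Parsa [12] showed that minimizing the number of axis-parallel moves of $k$ rectangles in a box is fixed-parameter tractable (FPT). They asked what happens for disks and with obstacles. De Berg et al. [6] gave FPT algorithms for unit squares in any convex polygon. Eiben, Kanj and Parsa [9] proved that minimizing the number of coordinated rectilinear moves of rectangles among obstacles is W[1]-hard. To my knowledge, no parameterized lower bound was known for deciding whether a motion of disks or squares exists.

### New results

**Theorem 1.** Consider motion planning for $k$ unit disks, labeled or unlabeled, in a convex polygon.

- (a) The problem is PSPACE-complete, even if all numbers are written in unary.
- (b) It is XL-hard when parameterized by $k$, and hence W[$t$]-hard for every $t$.
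- (c) Unless the Exponential Time Hypothesis (ETH) fails, it cannot be solved in time $f(k)N^{o(k)}$ for any function $f$.
- (d) There is a constant $c>0$ such that, for infinitely many $k$, there are arbitrarily large yes-instances in which every piecewise linear motion has at least $N^{ck}$ pieces.

Here XL is the class of problems decidable in space $f(\text{parameter})\cdot\log(\text{input length})$ for a computable $f$, and hardness is under FPT reductions.

**Theorem 2.** Statements (b), (c) and (d) also hold for axis-parallel unit squares among polygonal obstacles.

Part (c) establishes the Ramanathan–Alagar conjecture under ETH, up to a constant factor in the exponent. We do not determine that constant. Part (b) separates disks from squares, which are FPT in convex polygons [6]. Part (d) is unconditional, and it contrasts with the bound of $2k\cdot5^{k(k-1)}$ moves for rectangles in a box [12].

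The lower bounds also hold when robots move one at a time along axis-parallel segments. In particular, both the serial and the parallel axis-parallel problems of [12] become XL-hard with obstacles, already for unit squares.

### Idea of the proof

A convex container has no interior obstacles from which to build wires. We therefore first show that *two* global constraints suffice for hardness. Specifically, it is hard to decide connectivity in a set of the form

$$\Big\{z\in\mathbb R^r:\ \sum_i\alpha_i(z_i)\le0,\quad \sum_i\beta_i(z_i)\le 0\Big\}.$$

Four rows of disks then realize these two inequalities. Disks in the top row slide along the ceiling by amounts of order $\varepsilon$, and push the disks below them down by amounts of order $\varepsilon^2$. The curvature of the disks subtracts a quadratic from the profile of the ceiling, so a convex ceiling can encode nonconvex functions. The lower three rows add up the pushes.

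Some ingredients have precedents. Cellular automata are known to be XL-complete [10]. Forcing equality through sums and sums of squares goes back to Behrend [5]. Confining pieces to tiny displacements is used for packing problems in [2], and crossing rows and columns of squares are used in [3].

## 2. A combinatorial starting point

An instance of **Orbit** consists of:

- a map $\Phi:[n]^q\to[n]^q$, with $n\ge2$, where $\Phi(w)_i$ depends only on $w_{i-1},w_i,w_{i+1}$ and is given by a table;
- words $w^{\rm in}$ and $w^{\rm out}$ with $\Phi(w^{\rm out})=w^{\rm out}$.

Let $\tau(w)$ be the least $t$ with $\Phi^t(w)=w^{\rm out}$, or $\infty$ if there is none. Put $\tau=\tau(w^{\rm in})$. The question is whether $\tau<\infty$.

**Lemma 3.** Orbit is PSPACE-hard, and XL-hard when parameterized by $q$. Under ETH it has no $f(q)n^{o(q)}$ algorithm. For every $q$ there are instances with arbitrarily large $n$ and $n^{\Omega(q)}\le\tau<\infty$.

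*Proof.* Take a deterministic Turing machine with a read-only input of length $m$ and a work tape of $qb$ cells. Assume that on acceptance it erases the work tape, rewinds its heads, and stays in that configuration.

Cut the work tape into $q$ blocks of length $b$. A letter records the contents of a block and, if the work head is there, the state and both head positions. Thus $n=2^{O(b)}m$. With the input built into the tables, one step of the machine is a map $\Phi$ of the required form. The machine accepts exactly when $\tau<\infty$.

Taking $b=1$ gives PSPACE-hardness, and taking $b=\lceil\log m\rceil$ gives XL-hardness.

For 3-SAT with $v$ variables we have $m=v^{O(1)}$ and can take $b=O(v/q)$. For any $\gamma>0$ and a large enough fixed $q$, an $f(q)n^{o(q)}$ algorithm would then run in time $2^{\gamma v}v^{O(1)}$. This contradicts ETH.

A machine that counts in binary on its work tape gives the last claim. ∎

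From now on, a quantity is *polynomial* if its absolute value is bounded by a fixed polynomial in $n+q$. We will prove the following, both for disks in a convex polygon and for squares among obstacles.

**Proposition 4.** From an Orbit instance one can compute, in polynomial time, a motion planning instance with $k=\Theta(q)$ robots such that:

1. If $\tau<\infty$, there is a motion with inverse-polynomial clearance.
2. If there is a motion, then $\tau<\infty$, and every piecewise linear motion has at least $\tau-3$ pieces.

The robots cannot exchange places, so labels are irrelevant. For disks, all numerators and denominators are polynomial.

Theorems 1 and 2 follow from Lemma 3, Proposition 4 and membership in PSPACE [8].

For the claim about axis-parallel moves, note that a motion with inverse-polynomial clearance can be replaced by a simple path in a grid of inverse-polynomial mesh in $\mathbb R^{2k}$. This path consists of at most $(n+q)^{O(k)}$ serial axis-parallel moves. That number, written in binary, serves as the move bound in the problems of [12].

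### Clause systems

A *clause* on registers $v_1,\dots,v_\rho\in[2n]$ is a condition $\bigvee_i(v_i\in S_i)$, where the sets $S_i$ may be empty. Given a list of clauses, a vector is *valid* if it satisfies all of them.

**Lemma 5.** For $\rho=2q+2$, one can compute in polynomial time a list of clauses and valid vectors $v^{\rm in},v^{\rm out}$ such that:

1. If $\tau<\infty$, a sequence of valid vectors leads from $v^{\rm in}$ to $v^{\rm out}$, with each step changing one register by 1.
2. Every sequence of valid vectors from $v^{\rm in}$ to $v^{\rm out}$ in which each step changes every register by at most 1 has at least $\tau$ steps.

*Proof.* The registers are $X,Y\in[2n]^q$, a mode $\mu$ and a flag $b$. A vector with even entries represents a word, with $2a$ standing for the letter $a$. We require:

- $\mu\in\{1,2,3\}$ and $b\in\{1,2\}$;
- if $\mu\le2$, then $X$ has even entries;
- if $\mu\ge2$, then $Y$ has even entries;
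- if $(\mu,b)=(2,1)$, then $Y=X$;
- if $(\mu,b)=(2,2)$, then $Y=\Phi(X)$.

These requirements split into $O(q)$ conditions on at most six registers each. Use one clause for each forbidden tuple. Let $v^{\rm in}=(w^{\rm in},w^{\rm in},2,1)$, and define $v^{\rm out}$ likewise.

To get from $(w,w,2,1)$ to $(\Phi(w),\Phi(w),2,1)$, make the following changes in order, each by unit steps:

$$\mu\to1,\quad Y\to\Phi(w),\quad b\to2,\quad \mu\to3,\quad X\to\Phi(w),\quad b\to1,\quad\mu\to2.$$

This proves the first claim.

For the second, give a valid vector the rank $\tau(X)$ if $\mu\le2$, and $\tau(Y)$ if $\mu=3$. Consider two consecutive vectors. If both have $\mu\le2$, they have the same $X$ by parity, and so the same rank. Otherwise both have $\mu\ge2$ and the same $Y$, so both ranks lie in $\{\tau(Y),\tau(Y)+1\}$. The rank starts at $\tau$ and ends at 0. ∎

## 3. Two inequalities suffice

Put $r=\rho+1$ and $\Gamma=100r$.

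**Lemma 6.** In polynomial time one can compute piecewise linear 1-Lipschitz functions $\alpha_i,\beta_i:\mathbb R\to\mathbb R$ for $i\in[r]$, a polynomial integer $L$, and points $z^{\rm in},z^{\rm out}\in\mathbb Z^r$ with the following properties. Write

$$E(z)=\max\Big\{\sum_i\alpha_i(z_i),\ \sum_i\beta_i(z_i)\Big\}.$$

1. Both $\alpha_i(x)$ and $\beta_i(x)$ differ from $|x|$ by at most $L$.
2. The points $z^{\rm in},z^{\rm out}$ lie in $\{E\le-\Gamma\}$. If $\tau<\infty$, a path in this set joins them.
3. If a path in $\{E\le\Gamma\}$ joins them, then $\tau<\infty$. If the path is piecewise linear, it has at least $\tau-1$ pieces.

*Proof.* We first build an unscaled version.

**Construction.** Register $i\le\rho$ becomes a variable $x_i\in I_i=[0,2n]$, with the interval $[v-1,v]$ representing the value $v$. There is also a *clock* $x_r\in I_r=[0,1]$. The *phase* of a variable is $t_i=\operatorname{dist}(x_i,2\mathbb Z)\in[0,1]$.

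Let the clauses be $\bigvee_i(v_i\in S_{c,i})$ for $c=1,\dots,m$, and put $\delta=1/(4m+4)$. Let $b_c(t)$ equal 1 for $|t-4c\delta|\le\delta$, equal 0 for $|t-4c\delta|\ge2\delta$, and be linear in between. At most one $b_c$ is nonzero at any point, and all of them vanish at 0 and 1. Hence

$$\pi_i(x_i)=\sum_{c:\ v\notin S_{c,i}}b_c(t_i)\qquad\text{for }x_i\in[v-1,v]$$

defines a continuous function on $I_i$. With $K=\rho/\delta^2$, put

$$f_i^\pm(x_i)=K(t_i^2\pm2t_i)+\pi_i(x_i)\quad(i\le\rho),$$

$$f_r^\pm(x_r)=-K\rho\,(t_r^2\pm2t_r)-\rho+\tfrac12 .$$

Let $E_0=\max\{\sum_i f_i^+,\sum_i f_i^-\}$. Write $Q_1=\sum_{i\le\rho}(t_i-t_r)$, $Q_2=\sum_{i\le\rho}(t_i^2-t_r^2)$ and $\Pi=\sum_{i\le\rho}\pi_i$. Since $\sum_{i\le\rho}(t_i-t_r)^2=Q_2-2t_rQ_1$, we get

$$E_0=K(Q_2+2|Q_1|)+\Pi-\rho+\tfrac12\ \ge\ K\sum_{i\le\rho}(t_i-t_r)^2+\Pi-\rho+\tfrac12. \tag{1}$$

Equality holds when all phases agree.

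**From sequences to paths.** For a vector $v$ and $t\in[0,1]$, let $x(v,t)$ be the point with all phases equal to $t$ and with $x_i\in[v_i-1,v_i]$ for $i\le\rho$. If $v$ is valid, then $\Pi\le\rho-1$ at this point, so $E_0\le-1/2$.

If $v$ and $v'$ differ by 1 in a single register, then $x(v,t)=x(v',t)$ for $t=0$ or for $t=1$. So if $\tau<\infty$, Lemma 5 gives a path in $\{E_0\le-1/2\}$ from $x(v^{\rm in},0)$ to $x(v^{\rm out},0)$.

**From paths to sequences.** Take a path between these points in $\{E_0\le1/4\}$. Prepend the path $x(v^{\rm in},t)$ with $t$ going from 1 to 0. Append the path $x(v^{\rm out},t)$ with $t$ going from 0 to 1. By (1), throughout the path we have

$$|t_i-t_r|<\delta\ \text{ for all } i,\qquad \Pi<\rho .$$

A *sweep* is a minimal time interval in which the clock passes from $\delta$ to $1-\delta$, or the reverse. By uniform continuity there are finitely many sweeps, and their directions alternate.

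During a sweep no $x_i$ is an integer, so the vector $v_i=\lceil x_i\rceil$, $i\le\rho$, is constant. This vector is valid: if it violated clause $c$, we would have $\Pi=\rho$ when $t_r=4c\delta$.

Between consecutive sweeps, either $t_r<1-\delta$ throughout or $t_r>\delta$ throughout. In the first case no $x_i$ meets an odd integer, and in the second none meets an even integer. Either way, each $v_i$ changes by at most 1.

The first sweep has vector $v^{\rm in}$ and the last has $v^{\rm out}$. By Lemma 5, $\tau$ is finite and there are at least $\tau+1$ sweeps. At least $\tau-1$ of them belong to the original path, so its clock coordinate has at least $\tau-1$ monotone pieces.

**Scaling.** Extend $f_i^\pm$ to $\mathbb R$ by composing with the nearest-point map onto $I_i$. Let $S$ be a polynomial integer bounding all their Lipschitz constants, and put $G=8\Gamma S$. The functions

$$x\mapsto 8\Gamma f_i^\pm(x/G)+\operatorname{dist}(x,GI_i)$$

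are 1-Lipschitz. Let $\alpha_i$ and $\beta_i$ be their linear interpolations at the integers. Interpolation changes each value by at most 1. Put $z^{\rm in}=Gx(v^{\rm in},0)$ and $z^{\rm out}=Gx(v^{\rm out},0)$.

Property 1 holds for a polynomial $L$. If $x\in\prod_iI_i$ and $E_0(x)\le-1/2$, then $E(Gx)\le-4\Gamma+r\le-\Gamma$, which gives property 2. If $E(z)\le\Gamma$, then the point of $\prod_i I_i$ nearest to $z/G$ has $E_0\le(\Gamma+r)/(8\Gamma)\le1/4$. The nearest-point map is continuous and monotone in each coordinate, which gives property 3. ∎

## 4. Unit disks in a convex polygon

Put $J=4r+1$. We use columns $0,\dots,J$. Variable $i$ owns the *triple* of columns $4i-3,\ 4i-2,\ 4i-1$, called *left*, *middle* and *right*. The other columns, $0,4,\dots,4r$ and $J$, are *idle*.

There are $4J+3=16r+7$ disks. For $r=1$ their contact pattern would be:

```
C0    C1 -- C2 -- C3    C4    C5
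|     |     |     |     |     |
T0    T1    T2    T3    T4    T5
  \  /  \  /  \  /  \  /  \  /
   M0    M1    M2    M3    M4
  /  \  /  \  /  \  /  \  /  \
B0    B1    B2    B3    B4    B5
```

The disks $C_j$ are *cams*, and the others form the *frame*.

Each column gets a 1-Lipschitz function $\varphi_j$. In the triple of variable $i$, these are $\alpha_i$, $\beta_i$ and $0$, from left to right. In an idle column, $\varphi_j(z)=|z|$.

### 4.1 Parameters

All numbers in this subsection are polynomial. They describe a slight bending of the frame that allows the container to be convex.

Put $R=2(rL+\Gamma)+1$ and $U=2R$. For integers $j$, define

$$d_j=\begin{cases}(j+2)U&j\text{ odd},\\ 3JU(j-J)&j\text{ even},\end{cases}\qquad s_j=d_j+d_{j+1}.$$

Then $s_j-s_{j-1}$ equals $2U$ for even $j$ and $6JU$ for odd $j$.

Choose $a_{-1},\dots,a_J$ with $a_j-a_{j-1}=d_j$ and $\min_j a_j=1$. For $0\le j<J$, put $g_j=\sqrt3\,(a_{j-1}+a_{j+1})>0$. Define

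$$\lambda_j=\begin{cases}s_j-U-(g_{j+1}-g_j)&\text{if $j$ is a left column},\\ s_{j-1}+U&\text{otherwise}.\end{cases}$$

For middle and idle columns, put $u_j=\lambda_j$. For each middle column $j$, also put

$$u_{j-1}=\lambda_j+g_{j-1},\qquad u_{j+1}=\lambda_j-g_j.$$

Finally, let $\kappa_j=\lambda_j-u_j$. We need four properties.

- **(P1)** $s_{j-1}+U\le\lambda_j\le s_j-U$ for every column $j$.
- **(P2)** $\kappa_j=0$ for middle and idle $j$. For middle $j$, $\kappa_{j+1}=-\kappa_{j-1}=2U+g_j\ge1$.
- **(P3)** $g_j+u_{j+1}-u_j$ is 0 if $j$ and $j+1$ lie in one triple, and is at least $2U$ otherwise.
- **(P4)** $u_0=d_0+2U$ and $u_J\le d_J-2U$.

Property (P1) is immediate except for left columns. There $g_{j+1}-g_j=2\sqrt3\,(j+3)U$, which lies between 0 and $6JU-2U$. Property (P2) and the first case of (P3) follow by substitution. In the other case of (P3) we have $\kappa_j\ge0\ge\kappa_{j+1}$, so $u_{j+1}-u_j\ge\lambda_{j+1}-\lambda_j\ge2U$. For (P4), use $d_{-1}=U$ and $d_{J-1}=-3JU$.

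### 4.2 The disks and the container

Let $1/\varepsilon$ be a large polynomial integer, to be chosen last. In this section, $O(\cdot)$ hides polynomial factors that do not depend on $\varepsilon$. Put

$$h_j=\sqrt3-2\varepsilon a_j,\qquad e_j=\sqrt{4-h_j^2}=1+2\sqrt3\,\varepsilon a_j+O(\varepsilon^2).$$

The *reference centers*, which we denote by the names of their disks, are

$$B_0=(0,0),\qquad B_{j+1}=B_j+(2e_j,0),\qquad M_j=B_j+(e_j,h_j)\qquad(0\le j<J),$$

$$T_j=B_j+(e_j-e_{j-1},\ h_j+h_{j-1}),\qquad C_j=T_j+2\Big(\varepsilon u_j,\sqrt{1-\varepsilon^2u_j^2}\Big)\qquad(0\le j\le J).$$

The point $M_j$ is at distance exactly 2 from each of $B_j,B_{j+1},T_j,T_{j+1}$. Likewise, $C_j$ is at distance exactly 2 from $T_j$. Moreover,

$$T_{j+1}-T_j=\big(2+2\varepsilon g_j+O(\varepsilon^2),\ -2\varepsilon s_j\big), \tag{2}$$

$$T_j-B_j=\big(2\sqrt3\,\varepsilon d_j+O(\varepsilon^2),\ 2\sqrt3+O(\varepsilon)\big). \tag{3}$$

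We describe configurations in scaled coordinates:

- A frame disk $D$ has center $D+\varepsilon^2\big(\sqrt3\,x(D),\,y(D)\big)$.
- Cam $j$ has center $C_j+(2\varepsilon z_j,\ \varepsilon^2\eta_j)$.

Write $p_j=-y(T_j)$ for the amount by which $T_j$ is pushed down.

The region allowed for disk centers is the intersection of the following half-planes.

- **Floor:** the half-plane above the horizontal axis.
- **Ends:** the half-plane right of the line $B_0T_0$, and the half-plane left of the line $B_JT_J$.
- **Ceiling:** for each column $j$ and each integer $m\in[-R,R]$, the half-plane of points $C_j+(2\varepsilon z,\varepsilon^2\eta)$ with
$$-\eta\ \ge\ 2(\lambda_j+m)z-m^2+\varphi_j(m). \tag{4}$$

Move each bounding line outward by distance 1, and let $P_0$ be the intersection of the resulting half-planes. This is a convex polygon. A unit disk lies in $P_0$ exactly when its center lies in all the original half-planes.

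The container $P$ is a rounded copy of $P_0$. Approximate the half-planes by rational ones with sufficient inverse-polynomial accuracy, round the vertices of their intersection to $\varepsilon^4\mathbb Z^2$, and take the convex hull. Since $P_0$ contains a unit disk and has polynomial diameter, this yields in polynomial time a convex polygon within Hausdorff distance $\varepsilon^3$ of $P_0$. The support functions of $P$ and $P_0$ therefore differ by at most $\varepsilon^3$. Hence rounding changes the signed clearance of any disk from the boundary by at most $\varepsilon^3$.

Let $H_j(z)$ be the maximum over $m$ of the right side of (4). We have $2mz-m^2=z^2-(z-m)^2$, and $\varphi_j$ is 1-Lipschitz. Consequently,

$$\big|H_j(z)-2\lambda_jz-z^2-\varphi_j(z)\big|\le1\qquad\text{for }|z|\le R. \tag{5}$$

For the upper bound on $H_j$, use $|z-m|-(z-m)^2\le1/4$. For the lower bound, take the integer $m$ nearest to $z$.

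### 4.3 The contact inequalities

Section 4.4 will show that, up to small errors, a configuration is feasible when the following *slacks* are nonnegative, and conversely. None of them involves $\varepsilon$.

- **(S1) Frame contacts.** For each diagonal contact in the diagram, the slack is $\Delta x+\Delta y$ if the contact rises from left to right, and $\Delta x-\Delta y$ if it falls. Here $\Delta$ means right disk minus left disk.
- **(S2) Floor and ends.** The slacks are $y(B_j)$ for all $j$, and $x(B_0)$, $x(T_0)$, $-x(B_J)$, $-x(T_J)$.
- **(S3) Cam against frame.** The slack is $\eta_j+p_j+2u_jz_j+z_j^2$.
- **(S4) Cam against ceiling.** The slack is $-\eta_j-H_j(z_j)$.
- **(S5) Cam against cam.** For $j$ and $j+1$ in one triple, the slack is $z_{j+1}-z_j$.

Put $F_j(z)=2\kappa_jz+\varphi_j(z)$. By (5), for $|z_j|\le R$,

$$\text{the sum of (S3) and (S4) is within 1 of }\ p_j-F_j(z_j). \tag{6}$$

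Thus the term $z^2$ that made the ceiling convex has cancelled.

The frame consists of two zigzags, which cross at every $M_j$:

$$\text{odd: }\ B_0,M_0,T_1,M_1,B_2,\dots,T_J;\qquad \text{even: }\ T_0,M_0,B_1,M_1,T_2,\dots,B_J.$$

Follow one zigzag and record a sequence of *running values*. Begin with 0 and then $x$ of the first disk. On each rising stretch, record $x+y$ for each of its disks. On each falling stretch, record $x-y$ for each of its disks. Finish with $x$ of the last disk and then 0.

Let $\omega_0=\omega_J=1/2$, and $\omega_j=1$ otherwise. The increments of the sequence are:

- the $2J$ slacks (S1) along the zigzag;
- its two end-wall slacks;
- $2\omega_j\,y(B_j)$ at each of its disks $B_j$;
- $2\omega_jp_j$ at each of its disks $T_j$.

The increments sum to zero. So for each parity,

$$2\sum_{j\text{ of that parity}}\omega_jp_j\ +\ \big(\text{a sum of slacks with weights 1 or 2, of total weight }3J+2\big)=0. \tag{7}$$

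Each frame disk contributes exactly two running values in total, and they are independent linear forms in its $x$ and $y$. The running values, apart from the zeros at the ends, therefore form a coordinate system for the frame.

Put $\kappa=\max_j\kappa_j$ and $\theta=1/(10J\kappa)$. Write $\zeta_i=z_{4i-2}$ for the positions of the middle cams.

**Lemma 7.** There is a polynomial $\Lambda$, independent of $\varepsilon$, with the following property. Suppose that all $|z_j|\le R$ and all slacks are at least $-\theta$. Then $E(\zeta)\le\Gamma$, all $|z_j|<R$, and every other scaled coordinate has absolute value less than $\Lambda$.

*Proof.* By (6), $p_j\ge F_j(z_j)-2$. By (7), $\sum\omega_jp_j\le1$ for each parity. The weights $\omega_j$ of one parity sum to $J/2$, so

$$\sum_{j\text{ of that parity}}\omega_jF_j(z_j)\le J+1 .$$

For the even columns this says

$$\sum_i\beta_i(\zeta_i)+\sum_{j\text{ even and idle}}\omega_j|z_j|\le J+1. \tag{8}$$

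Now let $j=4i-2$. By (P2), (S5) and the Lipschitz property,

$$\begin{aligned}F_{j-1}(z_{j-1})+F_{j+1}(z_{j+1})&=2\kappa_{j+1}(z_{j+1}-z_{j-1})+\alpha_i(z_{j-1})\\&\ge\alpha_i(\zeta_i)+|z_{j-1}-\zeta_i|+|z_{j+1}-\zeta_i|-8\kappa\theta .\end{aligned}$$

The odd columns therefore give

$$\sum_i\Big(\alpha_i(\zeta_i)+|z_{4i-3}-\zeta_i|+|z_{4i-1}-\zeta_i|\Big)+\tfrac12|z_J|\le J+2. \tag{9}$$

Since $J+2\le\Gamma$, inequalities (8) and (9) imply $E(\zeta)\le\Gamma$. Substituting $\alpha_i(\zeta_i),\beta_i(\zeta_i)\ge|\zeta_i|-L$ into them gives $|z_j|\le2(rL+\Gamma)<R$ for every $j$.

Every increment of the running values is bounded below by a polynomial quantity, because $p_j\ge F_j(z_j)-2$ and the slacks are at least $-\theta$. The increments sum to zero, so they are also polynomially bounded above. This bounds all running values, and hence all frame coordinates. Finally, (S3) bounds $\eta_j$ below and (S4) bounds it above. None of these bounds involves $\varepsilon$. ∎

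**Lemma 8.** There is a continuous map $\Psi$ that assigns to each $\zeta$ with $E(\zeta)\le-\Gamma$ a configuration whose middle cams are at $\zeta$, with all $|z_j|\le R$ and all slacks at least $\theta$.

*Proof.* In triple $i$, set the three values of $z$ to $\zeta_i-\theta,\ \zeta_i,\ \zeta_i+\theta$. In idle columns set $z_j=0$. Since $|\zeta_i|\le rL$, all $|z_j|\le R$. Put

$$\eta_j=-H_j(z_j)-1,\qquad p_j=F_j(z_j)+3.$$

The slacks (S5) equal $\theta$, and the slacks (S4) equal 1. By (6), the slacks (S3) are at least 1.

On each zigzag, set every slack except the one at the right wall equal to 1. Together with the $p_j$, this determines the running values and hence the frame. For each parity,

$$\sum\omega_jp_j\le-\Gamma+5r\kappa\theta+\tfrac32J\le-\Gamma+1+\tfrac32J .$$

By (7), the remaining slack is at least $2\Gamma-6J-3\ge1$. ∎

### 4.4 The slacks describe the true geometry

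Let $\mathcal B\subset\mathbb R^{2k}$ be the box of configurations in which all $|z_j|\le R$ and all other scaled coordinates have absolute value at most $\Lambda$.

**Lemma 9.** For a small enough inverse-polynomial $\varepsilon$, every configuration in $\mathcal B$ satisfies the following.

1. If it is feasible in $P$, all its slacks are at least $-\theta$.
2. If all its slacks are at least $\theta$, it is feasible in $P$ with clearance at least $10\varepsilon^3$.

*Proof.* We examine every pair of disks, and every disk against every half-plane defining $P_0$.

In $\mathcal B$, the centers of $B_j$, $M_j$, $T_j$ and $C_j$ are within $O(\varepsilon)$ of

$$(2j,0),\qquad(2j+1,\sqrt3),\qquad(2j,2\sqrt3),\qquad(2j,2\sqrt3+2),$$

respectively. So every gap not listed below is bounded below by a positive constant.

*Horizontal neighbors in the frame.* Their reference centers differ horizontally by a sum of two numbers $e_j$, and they move by $O(\varepsilon^2)$. Since all $a_j\ge1$, the gap is at least $\varepsilon$.

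*Diagonal frame contacts.* The reference difference vector has length exactly 2 and equals $(1,\pm\sqrt3)+O(\varepsilon)$. The squared distance is therefore

$$4+2\sqrt3\,\varepsilon^2(\Delta x\pm\Delta y)+O(\varepsilon^3).$$

This gives (S1).

*Cam $j$ and $T_j$.* The squared distance is

$$4+4\varepsilon^2\big((u_j+z_j)^2-u_j^2+\eta_j+p_j\big)+O(\varepsilon^3).$$

This gives (S3).

*Neighboring cams.* By (2), their distance is

$$2+2\varepsilon\,(g_j+u_{j+1}-u_j+z_{j+1}-z_j)+O(\varepsilon^2).$$

By (P3), this gives (S5) within a triple. For the other pairs the gap is at least $\varepsilon$, because $2U-2R\ge2$.

*Floor and ends against the frame.* The gap between $B_j$ and the floor is $\varepsilon^2y(B_j)$. By (3), the end lines make angles $O(\varepsilon)$ with the vertical. So the gaps at $B_0,T_0,B_J,T_J$ are $\sqrt3\,\varepsilon^2$ times the corresponding slacks (S2), up to $O(\varepsilon^3)$.

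*Ends against cams.* By (3), the center of cam 0 lies to the right of the line $B_0T_0$ by $2\varepsilon(u_0+z_0-d_0)+O(\varepsilon^2)$. The center of cam $J$ lies to the left of the line $B_JT_J$ by $2\varepsilon(d_J-u_J-z_J)+O(\varepsilon^2)$. By (P4), both gaps are at least $\varepsilon$.

*A cam against the ceiling lines of its own column.* The least vertical gap is exactly $\varepsilon^2$ times the slack (S4). These lines have slopes $O(\varepsilon)$.

*Cam $l$ against a ceiling line of column $j\ne l$.* The line (4) has slope $-\varepsilon(\lambda_j+m)$ and passes within $O(\varepsilon^2)$ of $C_j$. By (2), its height above the center of cam $l$ is, up to $O(\varepsilon^2)$,

$$2\varepsilon\sum_{i=j}^{l-1}(s_i-\lambda_j-m)\quad\text{if }l>j,\qquad 2\varepsilon\sum_{i=l}^{j-1}(\lambda_j+m-s_i)\quad\text{if }l<j.$$

The $s_i$ are increasing, so by (P1) each summand is at least $U-R\ge1$. The gap is at least $\varepsilon$.

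In summary, each slack $\sigma$ corresponds to a signed gap $c\,(\sigma+O(\varepsilon))$ with $c\ge\varepsilon^2/2$, and all other gaps are at least $\varepsilon$. Passing from $P_0$ to $P$ changes clearances by at most $\varepsilon^3$. Both claims follow once $\varepsilon$ is smaller than $\theta$ by a sufficient polynomial factor. ∎

### 4.5 Proof of Proposition 4 for disks

The start and target are $\Psi(z^{\rm in})$ and $\Psi(z^{\rm out})$, with centers rounded to $\varepsilon^4\mathbb Z^2$. By Lemmas 7 and 8, every configuration $\Psi(\zeta)$ lies in $\mathcal B$. By Lemma 9 it has clearance at least $10\varepsilon^3$. In particular, each rounded configuration is joined to its unrounded version by one linear motion with clearance at least $\varepsilon^3$.

If $\tau<\infty$, apply $\Psi$ to the path from Lemma 6(2). This gives the required motion.

Conversely, take any motion, and add the two linear pieces so that it runs from $\Psi(z^{\rm in})$ to $\Psi(z^{\rm out})$. By Lemmas 9 and 7, every feasible configuration in $\mathcal B$ lies in the *interior* of $\mathcal B$. The motion therefore never leaves $\mathcal B$. In particular, the disks cannot exchange places.

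By Lemma 7, $E(\zeta)\le\Gamma$ throughout the motion. Since $\zeta$ is an affine function of the configuration, Lemma 6(3) gives $\tau<\infty$ and the bound of $\tau-3$ pieces.

All coordinates are polynomially bounded multiples of $\varepsilon^4$. This proves Proposition 4 for disks, and with it Theorem 1. ∎

## 5. Unit squares among obstacles

For squares, we replace the two global sums of Lemma 6 by local conditions.

### 5.1 Local clauses

Introduce variables $A_1,\dots,A_r$, with intended values $A_i=\sum_{l\le i}\alpha_l(z_l)$, and put $A_0=0$. Let $\|\cdot\|$ denote distance to the nearest integer. Require $A_r\le0$. For every $i$ and all $a,b\in\{0,\frac1{20},\dots,\frac{19}{20}\}$, also require

$$\max\Big\{\|A_{i-1}-a\|,\ \|\alpha_i(z_i)-b\|,\ \|A_i-a-b-\tfrac12\|\Big\}\ge\tfrac1{10}. \tag{10}$$

Do the same for the $\beta_i$, using new variables.

If the error $A_i-A_{i-1}-\alpha_i(z_i)$ is 0, the maximum in (10) is at least $1/6$ by the triangle inequality. If the error is $\pm1/2$, choose $a$ and $b$ to make the first two terms at most $1/40$. The third is then at most $1/20$, so (10) fails. Hence, along any path of solutions that starts at intended values, all errors stay below $1/2$ in absolute value. It follows that $E(z)\le r/2\le\Gamma$ along the path.

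Each requirement can be written as $\min\{\psi_1,\psi_2,\psi_3\}\le0$, where each $\psi_h$ is a piecewise linear function of one variable. For (10) use $3-30\|\cdot\|$, and for $A_r\le0$ use $A_r$ three times. At intended values with $E(z)\le-\Gamma$, the minimum is at most $-2$.

Replace each requirement by three clauses with two new variables $p,p'$:

$$[\psi_1\le0]\vee[1-p\le0],\qquad[\psi_2\le0]\vee[1-p'\le0],\qquad[\psi_3\le0]\vee[p+p'-1\le0].$$

These clauses imply the requirement. The intended values are $p=\chi(\psi_1)$ and $p'=\chi(\psi_2)$, where $\chi$ equals $-2$ on $(-\infty,-2]$, equals 2 on $[-1,\infty)$, and is linear in between. With these values, each clause has an inequality whose left side is at most $-1$.

All intended values are polynomial. Rescale the variables so that they lie in $[-1,1]$, and consider the functions on $[-3,3]$. Each function has polynomially many pieces and polynomial slopes. It is therefore the sum of a nondecreasing and a nonincreasing function of the same kind. After dividing by a polynomial, we obtain $O(r)$ clauses of the form

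$$[G_1+G_2\le0]\ \vee\ [G_3+G_4\le0]. \tag{11}$$

Here each $G_h$ is a monotone, 1-Lipschitz, piecewise linear function of one variable, with $|G_h|\le1/2$. The intended values depend continuously on $z\in\{E\le-\Gamma\}$, and they satisfy every clause with an inverse-polynomial margin $\gamma$.

The variables and clauses fall into $r$ groups of constant size. Clauses of group $i$ use only variables of groups $i-1$ and $i$.

### 5.2 Construction

Use squares of side 20. The *site* $(i,j)\in\mathbb Z^2$ has *home position* $i(20,-4)+j(4,20)$. Squares centered at home positions have disjoint interiors, and the pattern is invariant under quarter turns.

A *rod* is a directed horizontal or vertical run of consecutive sites, each holding a robot. The *signal* of a robot on a rod is the component, in the direction of the rod, of its displacement from home. Rods meet in four ways.

- **Variable.** A rightward rod and a leftward rod start at one site. The horizontal displacement of that robot is the value of the variable.

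- **Crossing.** A horizontal rod and a vertical rod pass through one site.

- **Branch.** A child rod starts at a site of a parent rod, heading $90^\circ$ clockwise from it. The branch has a continuous, nondecreasing, piecewise linear function $f:[-3,3]\to[-3,3]$, extended by constants. For a rightward parent, take the top right corner of the home square as origin and add the obstacle
$$\{(a,b)\in[-3.5,3.5]^2:\ b\ge-f(a)\}.$$
The interior of a robot displaced by $(x,y)\in[-3,3]^2$ avoids this obstacle exactly when $-y\ge f(x)$. Thus the child signal is at least $f$ of the parent signal. Other directions are obtained by rotation.

- **Clause.** A rightward rod and an upward rod end at a site $(i,j)$, with signals $\sigma_1$ and $\sigma_3$ there. A leftward rod and a downward rod end at $(i+1,j+1)$, with signals $\sigma_2$ and $\sigma_4$. The two centers differ by $(24-\sigma_1-\sigma_2,\ 16-\sigma_3-\sigma_4)$. For signals in $[-3,3]$, the two robots have disjoint interiors exactly when
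$$\sigma_1+\sigma_2\le4\quad\text{or}\quad\sigma_3+\sigma_4\le-4. \tag{12}$$

Put $(c_1,c_2,c_3,c_4)=(2,2,-2,-2)$. For each function $G_h$ in (11), join its variable to input $h$ of its clause by a chain of rods, each branching from the previous one.

If $G_h$ is nondecreasing, the chain leaves the variable's rightward rod, with $f(\sigma)=G_h(\sigma)+c_h$. Otherwise it leaves the leftward rod, with $f(\sigma)=G_h(-\sigma)+c_h$. All later branches use the identity. A left turn is made from three right turns and a crossing.

Place the $r$ groups in a row of boxes. Each box meets only a constant number of chains, and crossings are allowed, so boxes of constant size suffice. There are therefore $\Theta(r)$ robots. Draw the chains on a coarse grid, so that different junctions are at least five sites apart and rods are adjacent only at their junctions.

Enclose the layout, with a margin of empty sites, in a rectangle. At every unoccupied site put a $14\times14$ *block* obstacle centered at the home position.

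### 5.3 Proof of Proposition 4 for squares

**From solutions to configurations.** Given intended values, displace the variable robots accordingly. Let $\gamma'$ be a small constant multiple of $\gamma$. Along each rod, give each robot the signal of its predecessor plus $\gamma'$. At a branch, give the child the signal $f(\text{parent signal})+\gamma'$. Set all remaining displacement components to zero.

Chains have constant length and the functions $f$ are 1-Lipschitz. So the clause inputs are $G_h+c_h+O(\gamma')$, and all signals have absolute value below $2.6$. The configuration has clearance $\Omega(\gamma')$, for the following reasons.

- Consecutive robots on a rod have a gap of $\gamma'$.
- Clause pairs satisfy (12) with margin $\gamma/2$.
- Any other pair of diagonal neighbors consists of one robot that moves only horizontally and one that moves only vertically. Their homes differ by 24 in one coordinate, so they stay apart.
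- The homes of all remaining pairs differ by at least 32 in some coordinate.
- Displacements below 3 do not reach the blocks.
- A branch robot clears its own obstacle by construction. For a rightward parent, the next robot on the parent has its top edge at $b=-4$, below the obstacle. All other robots are farther away.

Use the configurations obtained from $z^{\rm in}$ and $z^{\rm out}$ as the start and target. The construction is continuous in $z$, so Lemma 6(2) gives a motion when $\tau<\infty$.

**From motions to solutions.** Consider a feasible configuration with all displacements in $[-4,4]^2$. Robots at horizontally adjacent sites have overlapping vertical extents, so their horizontal displacements are nondecreasing from left to right. Every maximal horizontal run of robots, including a run of length one, has a block at each end. These blocks confine its horizontal displacements to $[-3,3]$. The same holds vertically. By continuity, all displacements stay in $[-3,3]^2$ throughout any motion.

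Signals are therefore nondecreasing along rods. The branches then give $\sigma_h\ge G_h+c_h$ at every clause, so (12) implies (11). The variable robots thus trace a path of solutions that starts at intended values.

By Section 5.1, the $z$-coordinates of this path join $z^{\rm in}$ to $z^{\rm out}$ within $\{E\le\Gamma\}$. They are affine functions of the configuration, so Lemma 6(3) applies. This proves Proposition 4 for squares, and with it Theorem 2. ∎

## References

1. M. Abrahamsen, K. Buchin, M. Buchin, L. Kleist, M. Löffler, L. Schlipf, A. Schulz, J. Stade. Reconfiguration of unit squares and disks: PSPACE-hardness in simple settings. SoCG 2025. arXiv:2412.21017.
2. M. Abrahamsen, T. Miltzow, N. Seiferth. Framework for ∃ℝ-completeness of two-dimensional packing problems. FOCS 2020. arXiv:2004.07558.
3. M. Abrahamsen, J. Stade. Hardness of packing, covering and partitioning simple polygons with unit squares. FOCS 2024. arXiv:2404.09835.
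4. S. Basu, R. Pollack, M.-F. Roy. Computing roadmaps of semi-algebraic sets on a variety. J. Amer. Math. Soc. 13, 2000.
5. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. Proc. Natl. Acad. Sci. USA 32, 1946.
6. S. de Berg, J. Gudmundsson, P. Kramer, C. Rieck, S. Wong. Simplified algorithms and improved bounds for motion planning. arXiv:2603.16510, 2026.
7. T. Brocken, G. W. van der Heijden, I. Kostitsyna, L. E. Lo-Wong, R. J. A. Surtel. Multi-robot motion planning of k-colored discs is PSPACE-hard. FUN 2021. arXiv:2004.12144.
8. J. Canny. Some algebraic and geometric computations in PSPACE. STOC 1988.
9. E. Eiben, I. Kanj, S. Parsa. Motion planning of disk and rectangular robots. CCCG 2025.
10. M. Elberfeld, C. Stockhusen, T. Tantau. On the space and circuit complexity of parameterized problems: classes and completeness. Algorithmica 71, 2015.
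11. J. E. Hopcroft, J. T. Schwartz, M. Sharir. On the complexity of motion planning for multiple independent objects; PSPACE-hardness of the "warehouseman's problem". Int. J. Robotics Research 3, 1984.
12. I. Kanj, S. Parsa. On the parameterized complexity of motion planning for rectangular robots. SoCG 2024. arXiv:2402.17846.
13. G. Ramanathan, V. S. Alagar. Algorithmic motion planning in robotics: coordinated motion of several disks amidst polygonal obstacles. ICRA 1985.
14. J. T. Schwartz, M. Sharir. On the piano movers' problem III: coordinating the motion of several independent bodies. Int. J. Robotics Research 2, 1983.
15. K. Solovey, D. Halperin. On the hardness of unlabeled multi-robot motion planning. Int. J. Robotics Research 35, 2016.
16. P. Spirakis, C. K. Yap. Strong NP-hardness of moving many discs. Information Processing Letters 19, 1984.
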